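\documentclass[twocolumn,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}
\title{Musical consonance and the Farey hierarchy of synchronization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A model of musical tonality due to Buks ranks intervals by means of the
Arnold tongues of the sine circle map. It rests on the law $K^{q}$ for the
width of the $p/q$ tongue, which applies to one ratio at a time as the
amplitude $K$ tends to zero. We prove a hierarchy that holds for all ratios
at a fixed amplitude. There is $K_{0}>0$ such that, for $0<K\leq K_{0}$, the
widest tongue between any two Farey neighbors is that of their mediant. For
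every $K<1$ the same is true whenever the continued fraction of the mediant
is long enough. This rule has been observed numerically since the 1980s. We
also obtain a formula for the widths that is accurate up to absolute constant
factors, and show that the ranking by denominators fails at every fixed small
amplitude.
\end{abstract}
\maketitle

\section{Introduction}

Several theories of hearing associate consonance with synchronization
\cite{CGP,Shapira,Buks}. In Ref.~\cite{Buks} a self-excited oscillation
driven by a tone is described by the sine circle map. The width of its
locking interval at the ratio $p/q$ is of order $K^{q}$ as $K\to0$
\cite{Arnold,Ban1}. This motivates the effective harmonic detuning
$|f-p/q|^{1/q}$, by which musical intervals are then sorted. The law $K^{q}$
is not uniform in $p/q$. It orders a finite list of ratios only below an
amplitude that depends on the list.

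At a fixed amplitude, the expected order is that of the Farey tree: the widest
tongue between two Farey neighbors should belong to their mediant. This rule
comes from numerical work \cite{JBB,CSS}, and it is used in models of pitch
perception \cite{CGP}. The closest results that we know concern particular
sequences of ratios. Along sequences such as $1/n$ the widths scale as
$n^{-3}$, which was studied numerically in \cite{EFU} and analytically in
\cite{Jonker,Davie} (see \cite{Gon} for a complex counterpart). Along the
convergents of the rotation number of a Herman ring they obey an exponential
upper bound \cite{Ban2}. We know of no proof of the Farey rule for all ratios
at any fixed $K>0$.

Here we prove the rule for all ratios at small $K$, and for all ratios with
long continued fractions at any $K<1$. There are two difficulties. Lower
bounds are needed for exponentially thin tongues, with no arithmetic
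restriction on $p/q$. Moreover, the ratio of two widths that must be compared
can be arbitrarily close to one.

The proof uses the extension of the map to the complex plane. Horn maps and
their perturbation \cite{Shi}, their covering property and the associated
length--area estimates \cite{BE}, and a differential inequality for integral
means \cite{Pom} are borrowed tools. The main new ingredients are a bound that
is uniform in $p/q$ (Lemma~\ref{L1}) and the two comparisons of adjacent
tongues in Sec.~\ref{SecH}. Uniform bounds in a similar spirit were obtained
for neutral quadratic polynomials in \cite{DL}; they are not used here.

\section{Synchronization and the Farey tree}

For $0<K<1$ consider
\begin{equation}
F(z)=z+\alpha-\frac{K}{2\pi}\sin2\pi z .
\end{equation}
Its winding number is $W(\alpha)=\lim F^{n}(0)/n$. The tongue of a rational
$r$ is the interval $W^{-1}(r)$, and $\Delta(r)$ is its length. Since
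$W(\alpha+1)=W(\alpha)+1$ and $W(-\alpha)=-W(\alpha)$,
\begin{equation}
\Delta(r+1)=\Delta(-r)=\Delta(r). \label{sym}
\end{equation}
Reduced fractions $r=p/q$ and $\hat r=\hat p/\hat q$ are Farey neighbors if
$|p\hat q-\hat pq|=1$. Their mediant is
$r\oplus\hat r=(p+\hat p)/(q+\hat q)$.

\begin{theorem}\label{T1}
(a) There is $K_{0}>0$ such that, for $0<K\leq K_{0}$, all Farey neighbors
$r,\hat r$ and all rationals $s\neq r\oplus\hat r$ strictly between them,
\begin{equation}
\Delta(s)<\Delta(r\oplus\hat r)<\min\{\Delta(r),\Delta(\hat r)\}.
\label{Farey}
\end{equation}
(b) For every $K_{1}<1$ there is $\ell$ such that (\ref{Farey}) holds for
$0<K\leq K_{1}$ whenever the continued fraction of $r\oplus\hat r$ has at
least $\ell$ terms.
\end{theorem}

Both parts follow from one criterion. At the right end of the $p/q$ tongue,
$F$ has a parabolic cycle, which cuts the circle into intervals
$I_{1},\dots,I_{q}$. Let $\eta$ be the imaginary part of the attracting Fatou
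coordinate of a critical point, as defined in Sec.~\ref{SecE}. It is known as
the \'Ecalle height. The harmonic sequence of $p/q$ is
\begin{equation}
r_{n}=\frac{p_{0}+np}{q_{0}+nq},\qquad n\geq1,
\end{equation}
where $p_{0}q-pq_{0}=1$ and $0\leq q_{0}<q$.

\begin{theorem}\label{T2}
There is an absolute constant $\eta_{0}$ such that, for all $0<K<1$ and all
$p/q$ with $\eta\geq\eta_{0}$,
\begin{equation}
\Delta(p/q)\asymp\Big(\eta\sum_{j=1}^{q}|I_{j}|^{-1}\Big)^{-1},
\label{width}
\end{equation}
and $\Delta(r_{n+1})<\Delta(r_{n})$ for every $n\geq1$.
\end{theorem}

The letters $C,c$ and the symbols $O,\asymp$ refer to positive constants
independent of $K$ and $p/q$, unless stated otherwise. We write $z=x+iy$ and
$S_{a}=\{|y|<a\}$, and $\HH$ is the upper half plane. Juxtaposed maps are
composed, and a map is called real if it commutes with complex conjugation.
We freely use the Koebe and Beurling estimates and extremal length
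\cite{Pom}, the measurable Riemann mapping theorem with parameters
\cite{Ahl}, and the local theory of parabolic points \cite{Mil}.

\section{Edge of a tongue}\label{SecE}

\subsection{Fatou coordinates}

Let $\alpha$ be the right end of the $p/q$ tongue and put $G=F^{q}-p$. Then
$G(x)\geq x$ on $\R$, with equality somewhere. The map $F$ has no finite
asymptotic value \cite{Ban1}. Modulo $1$ it has two critical points, which are
simple, nonreal and conjugate. Every cycle of attracting petals attracts one
of them, and a cycle of real petals attracts both. Hence the real fixed points
$x_{j}$ of $G$ are double and form a single cycle. In increasing order they
satisfy $x_{j+q}=x_{j}+1$ and $F(x_{j})=x_{j+p}$. Put $I_{j}=(x_{j},x_{j+1})$.

Let $\psi_{j}$ be a real inverse attracting Fatou coordinate at $x_{j+1}$, so
that $G\psi_{j}(w)=\psi_{j}(w+1)$. It is univalent on a right half plane, and
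is continued to the left by pulling back with $F$. Only a critical point can
obstruct this. An obstruction does occur, since $\CC$ cannot be mapped
univalently into a basin. It occurs at a nonreal $w$, since $F$ is a
diffeomorphism of $\R$. After shifting the index and making real translations
of $w$, we may assume that $\psi_{0}(i\eta)$ is a critical point of $F$, with
$\eta>0$, and that
\begin{equation}
\psi_{j+q}=\psi_{j}+1,\qquad F\psi_{j}(w)=\psi_{j+p}(w+e_{j}).
\label{equiv}
\end{equation}
Here $e_{j}=1$ if $q$ divides $j$, and $e_{j}=0$ otherwise. The $\psi_{j}$ are
univalent, with disjoint images, on
\[
\Omega=\CC\setminus(\{\pm i\eta\}+(-\infty,0]).
\]
Each has a square root branch point at $i\eta$, and the critical values of $G$
are the points $\psi_{j}(1\pm i\eta)$. The arc
$\Gamma_{j}=\psi_{j}(i\eta+[1,\infty))$ lies in $\HH$ and lands at $x_{j+1}$.
The branch point has the following consequence.

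\smallskip\noindent
(P) \emph{The branch of $G^{-1}$ that fixes $x_{j+1}$ cannot be continued
along the whole of $\Gamma_{j}$.}
\smallskip

The domain $U=\HH\setminus\bigcup_{j}\Gamma_{j}$ is simply connected. Let
$\Psi_{j}$ be a real inverse repelling Fatou coordinate at $x_{j}$. It is
entire, and its inverse branches extend to every simply connected domain that
avoids the closure of the orbits of the critical values. Indeed, the
corresponding branches of $G^{-k}$ exist there and omit the fixed points. By
Montel's theorem they converge to $x_{j}$, so they enter the repelling petal
(compare \cite{BE}).

Consequently $\Psi_{j}$ maps a domain $D_{j}\subset\HH$ conformally onto $U$,
where $D_{j}$ contains all points of $\HH$ that are far enough to the left.
The union of $\R$, the $\Gamma_{j}$ and their conjugates is forward invariant.
Therefore $D_{j}-1\subset D_{j}$, and $V_{j}=\Psi_{j}(D_{j}-1)$ is a component
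of $G^{-1}(U)$. The iterates of the inverse branch $U\to V_{j}$ converge to
$x_{j}$, so the $V_{j}$ are \emph{pairwise disjoint}.

Using $\Psi_{j}^{-1}:U\to D_{j}$, define
\begin{align*}
E^{-}&=\Psi_{j}^{-1}\psi_{j} &&\text{on }0<\Im w<\eta,\\
E^{+}&=\Psi_{j}^{-1}\psi_{j-1} &&\text{on }\Im w>\eta.
\end{align*}
The images of these two regions under $\psi_{j}$ and $\psi_{j-1}$ are
connected subsets of $G^{-1}(U)$. They meet $V_{j}$ near $x_{j}$, so they lie
in $V_{j}$. Thus $E^{\pm}$ commute with $w\mapsto w+1$. They are univalent
with disjoint images, and $E^{-}$ extends across $\R$ by reflection.

We normalize $\Psi_{j}$ so that $E^{-}(w)-w$ has mean zero. The function
$(E^{\pm})'-1$ is periodic with mean zero, and by Koebe's theorem it is
bounded at unit distance from the boundary. Fourier expansion gives, for
$w\in\HH$ with $d=|\Im w-\eta|\geq2$,
\begin{equation}
\begin{split}
E^{-}(w)&=w+O(e^{-2\pi d}),\\
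E^{+}(w)&=w+\kappa_{j}+O(e^{-2\pi d}),
\end{split}\label{horn}
\end{equation}
for some $\kappa_{j}\in\CC$. Disjointness gives $\Im\kappa_{j}\geq-C$. The
$\Psi_{j}$ now also satisfy (\ref{equiv}). Following the cycle for less than
one period, we find that for all $j,k$
\begin{equation}
|\kappa_{j}-\kappa_{k}|\leq1,\qquad D_{k}-1\subset D_{j}. \label{indep}
\end{equation}

\subsection{A uniform bound}

\begin{lemma}\label{L1}
If $\eta\geq C$, then $|\kappa_{j}|\leq C$ and
\[
\HH\setminus D_{j}\subset\{\Re w\geq-C,\ |\Im w-\eta|\leq C\}.
\]
\end{lemma}

\begin{proof}
By (\ref{horn}), $\HH\setminus D_{j}$ lies in the band
$-C\leq\Im w-\eta\leq\Im\kappa_{j}+C$. If the lemma fails, there is a sequence
of maps with $\eta\to\infty$ for which either $|\kappa_{j}|\to\infty$, or
$\kappa_{j}$ is bounded and $\inf\Re(\HH\setminus D_{j})\to-\infty$. By
(\ref{indep}) this holds uniformly in $j$.

Fix a large constant $s_{0}$. Consider the points
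$b_{j}=\psi_{j}(i\eta+1/2)$ and the curves
\[
\gamma_{j}^{\pm}(s)=\psi_{j}(i\eta\pm is),\qquad s_{0}\leq s\leq\eta/2 .
\]
By the Schwarz lemma, both curves start at bounded distance from $b_{j}$ in
the hyperbolic metric of $U$. In the chart $D_{j}$, the curve $\gamma_{j}^{-}$
reads $i\eta-is+O(1)$. In $D_{j+1}$, the curve $\gamma_{j}^{+}$ reads
$i\eta+\kappa_{j+1}+is+O(1)$.

Koebe's theorem shows that $\gamma_{j}^{\pm}(s_{0})$ is within
$O(|\psi_{j}'(i\eta\pm is_{0})|)$ of $\Gamma_{j}$. The hyperbolic density of a
simply connected domain is comparable to the reciprocal distance to its
boundary. Hence, in each chart, the boundary passes within $O(1)$ of the
starting point, and the density at the point with parameter $s$ is
$\asymp1/s$. The curves are therefore quasigeodesics with uniform constants.
Points of $D_{j}\setminus(D_{j}-1)$ are within distance $1$ of
$\partial D_{j}$, and $\gamma_{j}^{+}\subset V_{j+1}$ avoids $V_{j}$. It
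follows that
\begin{equation}
\operatorname{dist}_{U}(\gamma_{j}^{-}(s),\gamma_{j}^{+})\geq c\log s-C.
\label{apart}
\end{equation}

We now use a variant of the shortest interval argument of real dynamics.
Uniformize $U$ by $\HH$ so that $z\mapsto z+1$ remains a translation. The
heights of the $b_{j}$ are periodic in $j$. Choose $j$ for which the height is
least. Pass to the unit disk, sending $b_{j}$ to $0$ and $\infty$ to $1$. Then
$b_{j\pm1}$ lie in the horodisk $|\zeta-1/2|\leq1/2$.

Join $\gamma_{j}^{-}(\eta/2)$ to $\gamma_{j-1}^{+}(s_{0})$ by the following
path in $D_{j}$. It runs far to the left, then far up, then right within the
image of $E^{+}$, and finally down. Every curve in $D_{j}$ from
$\gamma_{j}^{-}(s_{0})$ to this path has diameter tending to infinity. If
$|\kappa_{j}|\to\infty$, the Euclidean distance already does. In the other
case, each component of $\CC\setminus D_{j}$ is unbounded. So one of them runs
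along the band from far on the left to $+\infty$, and a curve can cross the
band only by going around it.

By Beurling's estimate, the harmonic measure of the path, seen from
$\gamma_{j}^{-}(s_{0})$, tends to zero. In the disk the path therefore
approaches the boundary and its diameter tends to zero. It ends at bounded
hyperbolic distance from $b_{j-1}$, which lies in the horodisk. Hence
$\gamma_{j}^{-}(\eta/2)\to1$.

The same argument in $D_{j+1}$ gives $\gamma_{j}^{+}(\eta/2)\to1$. There the
path runs left, down to height $\eta/2$, right, and up to
$\gamma_{j+1}^{-}(s_{0})$. Quasigeodesics stay at bounded distance from
geodesics, so both curves follow the radius $[0,1)$ for longer and longer
times. This contradicts (\ref{apart}) for a large fixed $s$.
\end{proof}

\subsection{The first harmonic}

The next lemma is a uniform version of Fatou's argument that each attracting
petal needs a singular value.

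\begin{lemma}\label{L2}
If $\eta\geq C$, the coefficient of $e^{-2\pi iw}$ in the Fourier series of
$(E^{-})^{-1}(w)-w$ has modulus at least $ce^{-2\pi\eta}$.
\end{lemma}

\begin{proof}
The formula $E^{-}(w)=\Psi_{j}^{-1}G^{-k}\psi_{j}(w+k)$ continues $E^{-}$
along every path avoiding $\pm i\eta+\Z$. All branches invert one
single-valued map, namely $\Psi_{j}$ followed by the Fatou coordinate of the
basin. On a simply connected domain they are thus univalent, and distinct
branches have disjoint images. A turn around $i\eta$ changes the initial
branch, because it changes $\psi_{j}$.

Suppose that the lemma fails along a sequence with $\eta\to\infty$. By
(\ref{horn}) and Koebe's theorem, a subsequence of $E^{-}(i\eta+w)-i\eta$
converges on the universal cover of $\CC\setminus\Z$. By Hurwitz's theorem the
limit retains the properties just listed. In the variable $u=e^{-2\pi iw}$ its
inverse is a single-valued map of the form $u+O(u^{3})$ near $0$. The inverse
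branches of this map continue along all paths in $\CC\setminus\{0,1\}$, and
they omit $0$. The map is not the identity, since its inverse is branched.

It therefore has at least two attracting directions at $0$. For each of them,
the inverse Fatou coordinate can be pulled back from one half plane to the
next as long as its image omits $1$. This cannot go on forever, as there is no
univalent map $\CC\to\CC\setminus\{0\}$. So the orbit of $1$ converges to $0$
along two different directions, which is impossible.
\end{proof}

\section{Width of a tongue}

\subsection{An annulus of almost rigid rotation}

Let $R$ be a large constant, assume that $\eta/R$ is large, and put
\[
h=\frac{1}{2\pi}\log\frac{\eta}{R},\qquad \sigma=e^{2\pi(|y|-h)} .
\]
The constants in the next lemma do not depend on $R$.

\begin{lemma}\label{L3}
There is a real quasiconformal embedding $\Lambda:S_{h}\to\CC$, with
$\Lambda(j)=x_{j}$ and $\Lambda(z+q)=\Lambda(z)+1$, that has the following
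properties.

(i) Its Beltrami coefficient is $O(\sigma/R)$.

(ii) For $0\leq k\leq2q$, the function $\Lambda^{-1}F^{k}\Lambda(z)-z-kp$ and
its gradient are $O(\sigma/R)$ on $S_{h-1}$.

(iii) $\Lambda=\phi\chi$, where $\phi$ is real and univalent on $S_{h}$, and
$\chi$ is a homeomorphism of $S_{h}$ with $\Im\chi=y+O(1/R)$. Moreover
$\phi(z+Q)=\phi(z)+1$ with $Q=q(1+O(1/h))$.
\end{lemma}

\begin{proof}
For $0\leq y\leq h$ set $w=-\eta\cot\pi z$. Then
\[
\rho:=|w-i\eta|=\frac{\eta e^{-\pi y}}{|\sin\pi z|}\geq\frac{R}{\sigma},
\qquad |w'|=\frac{\pi\eta}{|\sin\pi z|^{2}} .
\]
Take the continuous argument of $w-i\eta$ that equals $-\pi/2$ on $x=1/2$. It
increases by $2\pi$ under $z\mapsto z+1$. Where it equals $2\pi j+\theta$ with
$-2\pi<\theta<0$, put $\Lambda(z)=\Psi_{j}(P_{j}(w))$, with
\[
P_{j}(w)=w+\sum_{\pm}a_{\pm}(\theta)\,(E^{\pm}(w)-w).
\]
Here $a_{\pm}$ are fixed smooth functions with values in $[0,1]$. We take
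$a_{-}=1$ for $\theta\geq-\pi/4$, $a_{-}=0$ for $\theta\leq-\pi/2$, and
$a_{+}(\theta)=a_{-}(-2\pi-\theta)$. Near $\theta=0$ we have
$\Lambda=\psi_{j}(w)$, and near $\theta=-2\pi$ we have
$\Lambda=\psi_{j-1}(w)$. So the pieces fit together analytically. The map
tends to $x_{j}$ as $z\to j$, and we extend it by reflection.

To check injectivity, note first that $\Re(E^{\pm}(w)-w)\geq-C$ everywhere.
Indeed, as $w$ approaches $i\eta+[2,3]$, the point $E^{\pm}(w)$ stays in a
bounded band. It can accumulate neither in $D_{j}$ nor at $-\infty$, where
$\Psi_{j}\to x_{j}$. Lemma~\ref{L1} and the minimum principle for periodic
harmonic functions give the claim.

Thus $P_{j}$ sends the part of its domain in the half band
$\{\Re w>0,\ |\Im w-\eta|<C\}$ into a similar half band with $\Re w>R-C$. Off
the half band it moves points by $O(1)$, and its derivative is close to the
identity. Where $a_{+}$ or $a_{-}$ equals $1$, it agrees with $E^{\pm}$, which
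are injective with disjoint images. For large $R$ it follows that $P_{j}$ is
injective. By Lemma~\ref{L1} its values lie in $D_{j}-1$. Since the $V_{j}$
and the $\Gamma_{j}$ are all disjoint, $\Lambda$ is an embedding.

The Beltrami coefficient of $P_{j}$ is $O(1/\rho)$, with gradient
$O(1/\rho^{2})$. The quantities $|w'|/\rho^{2}$, $|w''/w'|/\rho$, $1/|w'|$ and
$|w''|/|w'|^{2}$ are all $O(\sigma/R)$. This proves (i), with the same bound
for the gradient of the coefficient when $y>0$. By (\ref{equiv}), $F^{k}$
moves $w$ by $O(1)$, with derivative within $O(1/\rho)$ of the identity. This
proves (ii).

Let $\phi$ uniformize $\Lambda(S_{h})$. The length--area inequalities and (i)
give $h/Q=(h+O(1))/q$. On $0<y<h$, the periodic function $Y=\Im\chi$ solves an
equation $\mathcal{L}Y=\operatorname{div}(\mathsf{A}\nabla Y)=0$, and it
equals $y$ on the boundary. The matrices $\mathsf{A}-\mathrm{Id}$ and
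$\nabla\mathsf{A}$ are $O(\sigma/R)$. Hence $\mathcal{L}y=O(\sigma/R)$ and
$\mathcal{L}\sigma\geq\sigma$. The maximum principle for $\pm(Y-y)+C\sigma/R$
proves (iii).
\end{proof}

For large $R$,
\begin{equation}
|\chi(z_{1})-\chi(z_{2})-(z_{1}-z_{2})|<1/100 \label{local}
\end{equation}
whenever $z_{1},z_{2}\in S_{h-1}$ and $|z_{1}-z_{2}|\leq20$. This follows by
compactness: as $R\to\infty$, any local limit of translates of $\chi$ is
holomorphic and preserves imaginary parts, so it is a translation. We now fix
$R$, large enough also for Lemma~\ref{L6}.

Put $f=\phi^{-1}F\phi$. For $k\leq2q$, the map $f^{k}$ changes imaginary parts
by $O(1/R)$, so $|(f^{k})'-1|\leq1/2$ on $S_{h-3}$. Modulo $Q$, the real parts
of $f(z),\dots,f^{q}(z)$ have consecutive gaps between $1/2$ and $2$.

\subsection{Detuning}

Define $\mathcal{M}(y)=\int_{0}^{Q}|\phi'(x+iy)|^{-1}dx$ and
$J=\mathcal{M}(0)$. Koebe's theorem gives
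\begin{equation}
\sum_{k=1}^{q}|\phi'(f^{k}(z))|^{-1}\asymp\mathcal{M}(y),\quad
J\asymp\sum_{j=1}^{q}|I_{j}|^{-1}. \label{sums}
\end{equation}
We change $\alpha$ by $t/J$, where $t$ may be complex, and write $F_{t}=F+t/J$
and $f_{t}=\phi^{-1}F_{t}\phi$.

\begin{lemma}\label{L4}
Let $d=h-|y|\geq10$ and $|t|(h/d)^{4/5}\leq cd$. For $k\leq2q$, the point
$f_{t}^{k}(z)$ is defined and
\[
|f_{t}^{k}(z)-f^{k}(z)|\leq C|t|(h/d)^{4/5}.
\]
If $z$ and $t\neq0$ are real, then $(f_{t}^{q}(z)-f^{q}(z))/t\asymp1$.
\end{lemma}

\begin{proof}
We bound $\mathcal{M}$ by Pommerenke's method \cite[Ch.~8]{Pom}. Rescale the
strip so that its vertical coordinate is $v=\pi y/2h$. Bieberbach's inequality
becomes
\[
|\phi''/\phi'+i\tan v|\leq2/\cos v .
\]
The Laplacian of $|\phi'|^{-1}$ is $|\phi'|^{-1}|\phi''/\phi'|^{2}$, and its
$v$-derivative is $|\phi'|^{-1}\Im(\phi''/\phi')$. Squaring the inequality and
integrating over a period gives
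\[
\mathcal{M}_{vv}+2\mathcal{M}_{v}\tan v\leq(4+3\tan^{2}v)\mathcal{M},
\]
with $\mathcal{M}_{v}(0)=0$. For $v\geq0$, the function $\frac45\tan v+2$ is a
strict supersolution of the resulting Riccati inequality for
$\mathcal{M}_{v}/\mathcal{M}$. Hence $\mathcal{M}(y)\leq CJ(h/d)^{4/5}$.

Now put $z_{l}=f_{t}^{l}(z)$ and write
\[
z_{k}-f^{k}(z)=\sum_{l=1}^{k}
\big[f^{k-l}(z_{l})-f^{k-l}(f(z_{l-1}))\big].
\]
As long as the two orbits remain within $d/4$ of each other, Koebe's theorem
bounds the $l$th term by $C|t|J^{-1}|\phi'(f^{l}(z))|^{-1}$. The estimate
follows from (\ref{sums}) by induction on $k$. In the real case each term has
the sign of $t$ and is comparable to its bound.
\end{proof}

\begin{proof}[Proof of Eq.~(\ref{width})]
The map $\psi_{j}$ is univalent on $|\Im w|<\eta$ and sends $\R$ onto $I_{j}$.
Thus $\psi_{j}'\leq C|I_{j}|/\eta$ on $\R$. The reverse inequality holds on
$[\eta,2\eta]$, whose image has length $\asymp|I_{j}|$ by (\ref{local}) and
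the definition of $\Lambda$. Therefore
\begin{equation}
\max_{x\in\R}\,(\phi^{-1}G\phi(x)-x)\asymp1/\eta. \label{max}
\end{equation}
The left end of the tongue is reached when the maximum of $F_{t}^{q}(x)-p-x$
vanishes. By Lemma~\ref{L4} this happens at $-t\asymp1/\eta$. Now use
(\ref{sums}).
\end{proof}

\section{Harmonic sequences}\label{SecH}

We prove that $\Delta(r_{n+1})<\Delta(r_{n})$ when $h$ is large. For
$n\leq h^{9/8}$ the two widths differ by a large factor, and (\ref{width}) is
accurate enough. For larger $n$ we need a relative accuracy $o(1/n)$, which
will come from analyticity in $t$.

\subsection{Early terms}

\begin{lemma}\label{L5}
Let $h$ be large, and let $\hat p/\hat q$ be a Farey neighbor of $p/q$ with
$q\leq\hat q\leq2q$. Mark the objects at the right end of its tongue by hats.
Then
\[
\frac{\hat h}{\hat q}\geq\frac{h-Ch^{4/9}}{q},\qquad
\sum_{j=1}^{\hat q}|\hat I_{j}|^{-1}\geq c\sum_{j=1}^{q}|I_{j}|^{-1}.
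\]
\end{lemma}

\begin{proof}
Write $\hat F=F_{t}$. The map $\hat F^{q}-p$ has winding number $\pm1/\hat q$.
In the chart $\phi$ it thus moves some real point by at most $Q/\hat q\leq2$.
Lemma~\ref{L4}, Eq.~(\ref{max}) and monotonicity in $t$ give $|t|\leq C$. This
map then moves every real point by $O(1)$ in the chart, and it sends each
$\hat x_{j}$ to an adjacent one. Koebe's theorem gives
$\sum|\hat I_{j}|^{-1}\geq cJ$.

Take $d=C_{1}h^{4/9}$ with $C_{1}$ large. By Lemmas~\ref{L3} and \ref{L4},
$\phi^{-1}\hat G\phi$ moves the points of $S_{h-d}$ by at most
$C(h/d)^{4/5}=CC_{1}^{-9/5}d$. By Rouch\'e's theorem it has an inverse branch
on $S_{h-2d}$ that extends its real inverse. Property (P) shows that
$\hat\Gamma_{j}$ contains a point $\hat\psi_{j}(i\hat\eta+a)$, with $a\geq1$,
at height $h-2d$ in the chart. By Koebe's theorem the diameter of
$\hat\psi_{j}(i\hat\eta+[a,a+1])$ is comparable to the distance between its
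ends. These are related by $\hat G$, so the whole arc lies above height
$h-3d$.

In $\hat\Omega\cap\HH$, the extremal distance from $\R$ to
$i\hat\eta+[a,a+1]$ is at most
\[
\mathcal{E}=\frac{1}{2\pi}\log^{+}\hat\eta+C .
\]
To see this, lengthen the slit up to $i\hat\eta+a$. Use the radii of the slit
annulus $2<|w-i\hat\eta-a|<\hat\eta/2$, prolonged at both ends by families of
fixed shape. For bounded $\hat\eta$ use vertical segments.

The images of these curves under $\hat\psi_{1},\dots,\hat\psi_{\hat q}$ form
$\hat q$ families in disjoint domains, which embed disjointly in $\CC/\Z$. All
the curves cross the annulus $\phi(\{0<y<h-3d\})/\Z$. Hence
$\hat q/\mathcal{E}\leq Q/(h-3d)$, which gives the first inequality.
\end{proof}

Let $q_{k}$ be the denominator of $r_{k}$, and $h_{k}$ its value of $h$. Apply
Lemma~\ref{L5} along $p/q,r_{1},r_{2},\dots$. For $n\leq h^{9/8}$,
\[
\sum_{k\leq n}(kh)^{-5/9}\leq Cn^{4/9}h^{-5/9}\leq Ch^{-1/18}.
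\]
So by induction $h_{k}/q_{k}\geq h/2q$, and in particular $h_{k}\geq kh/2$,
for $k\leq n+1$. It follows that $nh_{n}^{-5/9}\leq Ch^{-1/18}$ and
\[
h_{n+1}-h_{n}\geq\frac{h_{n}}{n+1}-Ch_{n}^{4/9}\geq\frac{h}{8}.
\]
Equation (\ref{width}) and the second inequality of Lemma~\ref{L5} give
$\Delta(r_{n+1})\leq Ce^{-\pi h/4}\Delta(r_{n})$. This settles the early
terms.

\subsection{Reduction to a cylinder}

\begin{lemma}\label{L6}
After multiplying $t$ by a positive factor $\asymp1$, there is a bounded
holomorphic function $X_{t}(z)$ on $|t|<c/h$, $z\in S_{h-C}$, with the
following properties. It has period $1$ in $z$ and is real for real $t$. For
real $t$, the winding number of $F_{t}$ is $r_{n}$ exactly when
$g_{t}(z)=z+X_{t}(z)$ satisfies $g_{t}^{n}(x)=x+1$ for some real $x$. Modulo
$1$, $X_{t}$ has two zeros, counted with multiplicity, and their sum is zero.
Finally, for some $\epsilon\asymp e^{-2\pi h}$,
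\begin{align}
X_{0}&=\epsilon(1-\cos2\pi z)(1+O(\sigma)),\label{X0}\\
\partial_{t}X_{t}&=1+O(|t|h+h\sigma).\label{Xt}
\end{align}
\end{lemma}

\begin{proof}
We use the following construction twice. Let $\varphi$ be a quasiconformal
chart on $|x|<5$, $|y|<h-C$, in which a holomorphic map $B$ reads $z-1+e(z)$.
Suppose that $e$, $\nabla e$ and the Beltrami coefficient of $\varphi$ are
bounded by $\omega(y)$, where $\nu=\sup\omega+\int\omega\,dy$ is small. The map
\[
\varphi_{1}(z)=\varphi\big(z+(1-x)e(1+iy)\big),\quad0\leq x\leq1,
\]
satisfies $\varphi_{1}(iy)=B\varphi_{1}(1+iy)$. Extend its Beltrami
coefficient by zero to $\CC/\Z$, and let $\chi_{1}$ be the solution of the
Beltrami equation that fixes $0$. The Neumann series gives
$\bar\partial\chi_{1}=O(\nu)$ in $L^{1}\cap L^{4}$. The Cauchy kernel of the
cylinder lies in $L^{\infty}+L^{4/3}$, so $\chi_{1}=z+O(\nu)$. The conformal
map $\varphi_{1}\chi_{1}^{-1}$ extends by means of $B$ to a chart in which $B$
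is exactly $z-1$. The change of coordinate from $\varphi$ is $z+O(\nu)$.

Put $B_{t}=F_{t}^{q_{0}}-p_{0}$ and $G_{t}=F_{t}^{q}-p$. Apply the
construction to $\Lambda$ and $B_{0}$, with $\omega=C\sigma/R$, to get a chart
$\phi_{0}$ with $\phi_{0}(0)=x_{0}$. Apply it again to $\phi_{0}$ and $B_{t}$.
By Lemma~\ref{L4} we may take $\omega=C|t|(h/(h-|y|))^{4/5}$, so that
$\nu=O(|t|h)$. The resulting charts $\phi_{t}$ depend holomorphically on $t$.

Define $g_{t}=\phi_{t}^{-1}G_{t}\phi_{t}$. It commutes with $z-1$ because
$G_{t}$ commutes with $B_{t}$. For real $t$ the conjugacy extends to all of
$\R$. The winding number is $r_{n}$ exactly when $G_{t}^{n}B_{t}$ has a real
fixed point, which is the stated criterion.

The Fourier modes of $X_{0}$ of order at least two sum to $O(\sigma^{2})$.
Also $X_{0}$ has a double zero at $0$, and by (\ref{max}) its real maximum is
$\asymp e^{-2\pi h}$. This gives (\ref{X0}). Cauchy's estimate gives
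$\partial_{t}X_{t}=O(h)$. After increasing $C$ and decreasing $c$, Rouch\'e's
theorem shows that $X_{t}$ has two zeros. Their sum is holomorphic in $t$ and
is $O(|t|h)$, by the argument principle. We translate the chart to make it
vanish.

The nonconstant modes of $\partial_{t}X_{t}$ sum to $O(h\sigma)$. By
Lemma~\ref{L4}, $X_{t}(\phi_{t}^{-1}(x_{0}))$ is $O(|t|)$, with derivative
$\asymp1$ at $t=0$. It differs by $O(|t|h\epsilon)$ from the mean of
$X_{t}-X_{0}$. Rescale $t$ so that this mean has derivative $1$ at $0$.
Cauchy's estimate then gives (\ref{Xt}).
\end{proof}

\subsection{Late terms}

Suppose that $\Delta(r_{n+1})\geq\Delta(r_{n})$ along a sequence of examples
with $h\to\infty$ and $n\geq h^{9/8}$. Below, limits and $o(1)$ refer to this
sequence. Put
\[
N_{0}(t)=[t(t+2\epsilon)]^{-1/2},
\]
and define $t_{*}>0$ by $N_{0}(t_{*})=n$. We work in the disk
$\mathcal{D}=\{|t-t_{*}|<ct_{*}\}$, with $c$ small. Since $t_{*}\leq1/n$, we
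have $|t|h\to0$ there.

\emph{The model flow.} Write the zeros of $X_{t}$ as $\pm i\beta/2\pi$.
Evaluating (\ref{X0}) and the integral of (\ref{Xt}) at a zero gives first
$\epsilon(\cosh\beta-1)=O(|t|)$, and then $\epsilon(\cosh\beta-1)=t(1+o(1))$.
We choose the branch of $\beta$ that is positive for real $t$. Set
$M(z)=\epsilon(\cosh\beta-\cos2\pi z)$. The quotient $X_{t}/M$ is holomorphic,
periodic and bounded, and it equals $1+o(1)$ at $z=1/2$. Hence
\begin{equation}
X_{t}=M\,(1+o(1)+O(\sigma)). \label{XM}
\end{equation}
The time $T=\int_{1/2}^{z}dz/M$ satisfies
\[
\tan(\pi T/N)=\tanh(\beta/2)\tan\pi(z-1/2),
\]
where $N=1/(\epsilon\sinh\beta)=N_{0}(1+o(1))$. Thus $e^{2\pi iz}$ is a
M\"obius function of $e^{2\pi iT/N}$. The ends of the cylinder correspond to
$T\in\pm iH+N\Z$, where $H=N\beta/2\pi$. Both $N$ and $H$ tend to infinity,
with small arguments.

On the strip $\{aN+ibH:|a|<3/4,\ b\in\R\}$ put
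\[
L=\min\{|T-iH|,|T+iH|,|N|\}.
\]
The function $z(T)$ is injective modulo $1$ on the disk of radius $cL$ about
$T$. Koebe's theorem gives $M=O(1/L)$, and so $\sigma=O(1/L)+o(1)$. By
(\ref{XM}), in the region $L\geq C$ the map $g_{t}$ reads
\begin{equation}
T\mapsto T+1+O(1/L)+o(1). \label{transl}
\end{equation}

\emph{Exact coordinates.} We use the following standard fact \cite{Shi}. A
holomorphic map that is $C^{1}$-close to $T+1$, on a wide infinite strip
transverse to the real direction, is conjugate there to $T+1$ by a univalent
map. The conjugacy is unique up to an additive constant, and when normalized it
depends holomorphically on parameters.

Apply this on $1/4<\pm a<3/4$ to obtain $\Phi^{\pm}$; locally in $t$ these
strips can be kept fixed. By iteration, $\Phi^{+}$ extends univalently to
$-1/4<a<3/4$ with two sectors removed. The sectors have vertices $\pm iH+C$
and half angle $1/10$, and they open to the left. The map $\Phi^{-}$ extends
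to the symmetric region. Normalize both to vanish at $T=0$.

Regard $\Phi=\Phi^{\pm}$ as a function of $z$, and write $X=X_{t}$. Consider
points with $L$ large on the segment $[0,iH]$, or on $[0,\pm N/2]$. Around
such a point, $\Phi$ is univalent on a disk of radius $cL|X|$, and
$X'=O(1/L)$. Taylor's formula and Koebe's theorem give
\[
1=\Phi'X+\tfrac12\Phi''X^{2}+O(L^{-2}),
\]
and $\Phi'X=1+O(1/L)$. Cauchy's estimate for the latter yields
$\Phi''X^{2}=-X'+O(L^{-2})$. Therefore
\begin{equation}
\Phi'X=1+X'/2+O(L^{-2}). \label{Phi}
\end{equation}

By uniqueness, $\Theta_{0}(t)=\Phi^{+}(T)-\Phi^{-}(T-N)$ is independent of
$T$. Equations (\ref{XM}) and (\ref{Phi}) give $\Theta_{0}=N_{0}(1+o(1))$. The
map $E_{t}=\Phi^{+}(\Phi^{-})^{-1}$ commutes with translation by $1$. The
shift $T\mapsto T-N$ corresponds to $z\mapsto z-1$. So for real $t$ the
winding number is $r_{k}$ exactly when
\begin{equation}
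E_{t}(\zeta)-\zeta=\Theta_{0}(t)-k\quad\text{for some }\zeta\in\R .
\label{lock}
\end{equation}

The construction of $\Phi^{\pm}$ and $E_{t}$ also applies at $t=0$, with
$N=\infty$, $H=1/2\pi\epsilon$ and half planes in place of strips. It then
gives the ordinary Fatou coordinates. Thus $E_{0}$ equals $(E^{-})^{-1}$ up to
real translations.

\emph{The Fourier coefficients.} The oscillating part of $E_{t}$ is
exponentially small on $\R$, so we measure it near the top of the strip. Fix
$z_{*}=1/2+i(h-C_{2})$, with $C_{2}$ a large constant. Then $iH-T(z_{*})$ is
large but bounded, with argument $\pi/2+o(1)$. Define
\[
\xi(t)=\int_{1/2}^{z_{*}}\frac{1+X_{t}'/2}{X_{t}}\,dz,
\]
along the image of the segment $[0,T(z_{*})]$.

Pass to a subsequence along which $\epsilon e^{2\pi h}$ and
$X_{0}(z_{*}+\cdot)$ converge. Since $X_{t}-X_{0}=o(1)$, the maps
(\ref{transl}) converge in the variable $T-iH$. The convergence is uniform in
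$t\in\mathcal{D}\cup\{0\}$, and the limit does not depend on $t$. The same
holds for $\Phi^{\pm}-\Phi^{\pm}(z_{*})$. Indeed, these form a normal family.
Each limit conjugates the limit map univalently to a translation on a half
plane, and such a conjugacy is unique once normalized.

By (\ref{Phi}), $\Phi^{\pm}(z_{*})-\xi$ is an integral in $T$ whose integrand
is $O(L^{-2})$. The part with $|T-iH|>L_{0}$ is $O(1/L_{0}+|H|/|N|^{2})$, and
$|H|/|N|^{2}=O(h/n)\to0$. So these integrals also converge uniformly to limits
independent of $t$. Consequently the same is true, near $\Im\zeta=0$, of
\[
E_{t}(\xi+\zeta)-\xi-\zeta=\sum_{k\in\Z}a_{k}(t)e^{-2\pi ik\zeta}.
\]

Put $A_{t}(u)=\sum_{k\geq1}a_{k}(t)u^{k}$ and $\Theta=\Theta_{0}-a_{0}$. Both
are holomorphic in $t\in\mathcal{D}$, and $\Theta=N_{0}(1+o(1))$. Because the
limit of $A_{t}$ is independent of $t$, Cauchy's estimate gives
\begin{equation}
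|\partial_{t}A_{t}(u)|\leq o(1)\,|u|/t_{*}\qquad(|u|\leq1), \label{dA}
\end{equation}
after halving the radius of $\mathcal{D}$.

At $t=0$, the coordinate $\Phi^{-}$ equals $\Psi_{0}^{-1}\phi_{0}$ up to a
real constant. The definition of $\Lambda$ therefore gives
$\Im\xi(0)=\eta+O(1)$. Lemma~\ref{L2} now yields $|a_{1}(0)|\geq c$, and hence
$|a_{1}(t)|\asymp1$ on $\mathcal{D}$.

\emph{Monotonicity.} From now on $t\in\mathcal{D}$ is real. On the vertical
segment from $1/2$ to $z_{*}$, Eq.~(\ref{XM}) shows that $X_{t}$ has small
argument and that $|X_{t}|\asymp t+\sigma$. Moreover
\[
\partial_{t}\Im\xi=-\int_{0}^{h-C_{2}}
\Re\frac{\partial_{t}X_{t}}{X_{t}^{2}}\,dy+O(h).
\]
By (\ref{Xt}), the integrand is positive where $h\sigma\leq c$, and this part
contributes at least $c(t+\epsilon)^{-2}$ to the integral. The remaining part
is $O(\int h\sigma^{-1}dy)=O(h^{2})$. Since $h(t+\epsilon)\to0$, the function
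$\lambda(t)=e^{-2\pi\Im\xi(t)}$ is increasing. Also $\lambda\to0$.

The maximum and minimum of $E_{t}(\zeta)-\zeta-a_{0}$ on $\R$ are $m_{+}$ and
$-m_{-}$, where
\[
m_{\pm}(t)=\max_{|u|=\lambda(t)}\big(\pm2\Re A_{t}(u)\big)\asymp\lambda(t).
\]
By the maximum principle, such a maximum increases with the radius. Together
with (\ref{dA}), this shows that for $t'<t$
\begin{equation}
m_{\pm}(t')\leq m_{\pm}(t)\big(1+o(1)(t-t')/t_{*}\big). \label{mm}
\end{equation}

Direct differentiation gives
\begin{align*}
-t(\log N_{0})'&=\frac{t+\epsilon}{t+2\epsilon}\in[1/2,1],\\
-t(\log|N_{0}'|)'&=\frac{3(t+\epsilon)}{t+2\epsilon}-\frac{t}{t+\epsilon}
\geq\frac12 .
\end{align*}
By Cauchy's estimate, therefore,
\begin{equation}
-\Theta'\asymp n/t_{*},\qquad -t(\log|\Theta'|)'\geq1/3 . \label{Theta}
\end{equation}

Condition (\ref{lock}) reads $-m_{-}\leq\Theta-k\leq m_{+}$. For $k=n,n+1$ it
has solutions in $\mathcal{D}$, and none near the ends of its real diameter.
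Each of the two tongues is thus an interval $[t_{k}^{-},t_{k}^{+}]$ inside
$\mathcal{D}$. At its left end $\Theta-k=m_{+}$, and at its right end
$\Theta-k=-m_{-}$. By the mean value theorem,
\begin{equation}
t_{k}^{+}-t_{k}^{-}=
\frac{m_{+}(t_{k}^{-})+m_{-}(t_{k}^{+})}{|\Theta'(t_{k})|} \label{exact}
\end{equation}
for some $t_{k}$ in the tongue.

If $t$ lies in the tongue of $r_{n}$ and $t'$ in that of $r_{n+1}$, then
$\Theta(t')-\Theta(t)=1+o(1)$, so $t-t'\asymp t_{*}/n$. On passing from $k=n$
to $k=n+1$, the numerator in (\ref{exact}) is multiplied by at most
$1+o(1/n)$, by (\ref{mm}). The denominator is multiplied by at least $1+c/n$,
by (\ref{Theta}). As $t$ is an affine function of $\alpha$, we get
$\Delta(r_{n+1})<\Delta(r_{n})$. This contradiction completes the proof of
Theorem~\ref{T2}.

\section{Hierarchy of musical intervals}

It remains to verify the hypothesis of Theorem~\ref{T2}. We use the classical
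Schwarzian estimate for circle maps.

\begin{lemma}\label{L7}
Fix $K_{1}<1$. Along any sequence of tongue edges with $K\leq K_{1}$ and
$K\max_{j}|I_{j}|\to0$, we have $\eta\to\infty$.
\end{lemma}

\begin{proof}
Here constants may depend on $K_{1}$. On a fixed strip about $\R$, both
$F''/F'$ and the Schwarzian derivative $\mathcal{S}F$ are bounded by $C_{3}K$.
Let $\mathcal{N}$ be the $c|I_{0}|$-neighborhood of $I_{0}$, with $c$ small.
We claim that for $k\leq q$ the oscillation of $\log(F^{k})'$ on $\mathcal{N}$
is at most $2C_{3}$. If this holds for $k$, then $F^{k}(\mathcal{N})$ lies in
the strip and has diameter at most $2|I_{kp}|$. The claim follows by
induction, because $\sum_{j=1}^{q}|I_{j}|=1$.

The chain rule now gives
$|I_{0}|^{2}|\mathcal{S}G|\leq CK\sum|I_{j}|^{2}\to0$ on $\mathcal{N}$. After
rescaling $I_{0}$ to unit length, every limit of $G$ is a M\"obius map with
two fixed points of multiplier $1$. It is therefore the identity.

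If $\eta$ stayed bounded, Koebe's theorem would give
\[
|\psi_{0}(a+i\eta)-\psi_{0}(a)|\leq C|\psi_{0}(a+1)-\psi_{0}(a)|
\]
for all $a\geq1$. The right side is $o(|I_{0}|)$. Then $\Gamma_{0}$ would lie
in the domain of the branch of $G^{-1}$ close to the identity, contrary
to (P).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Lemma~\ref{L7} there is $K_{0}$ such that $\eta\geq\eta_{0}$ for all $p/q$
when $K\leq K_{0}$. Every noninteger rational is the mediant of two neighbors,
called its parents. By (\ref{sym}) we may assume that the left parent $p/q$
has the smaller denominator. The rational is then $r_{n+1}$ for some $n\geq1$,
and its other parent is $r_{n}$. Theorem~\ref{T2} shows that every such tongue
is narrower than that of its parent with the larger denominator.

This gives
\[
\Delta(r_{n+1})<\Delta(r_{n})\leq\Delta(r_{1})\leq\Delta(p/q).
\]
The last step is the same statement for $r_{1}$ if $q>1$, and it is an
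equality if $q=1$. Every $s$ in (\ref{Farey}) is reached from $r\oplus\hat r$
by a chain in which each term is the parent, with the larger denominator, of
the next. This proves (a).

For (b) we use Denjoy's estimate (see, e.g., \cite{KT}). If $P/P'$ is the
$k$th convergent of an irrational winding number, then
$\max_{x}|F^{P'}(x)-P-x|\leq Ce^{-ck}$. The constants depend only on the
variation of $\log F'$, and hence on $K_{1}$. Approaching a tongue edge
through irrational winding numbers, we see that $\max|I_{j}|\to0$ uniformly as
the length of the continued fraction of $p/q$ grows. Every base ratio $p/q$
used above has length at least $\ell-O(1)$. So Lemma~\ref{L7} and
Theorem~\ref{T2} apply to all of them once $\ell$ is large.
\end{proof}

For example, at any one amplitude $K\leq K_{0}$ the whole infinite sequence of
intervals between consecutive overtones is strictly ordered:
\[
\Delta(2/1)>\Delta(3/2)>\Delta(4/3)>\Delta(5/4)>\cdots .
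\]
Its terms $3/2$, $4/3$, $5/4$, $6/5$, $9/8$ and $16/15$ appear in this order
in Table~I of \cite{Buks}. The same $K_{0}$ serves for every branch of the
Farey tree, and so for the just intervals of a musical system with any number
of notes.

The Farey order cannot be replaced by the order of denominators, which the law
$K^{q}$ suggests. Fix a sufficiently small $K$ and take $p/q=0/1$. In
(\ref{exact}) we have $\Im\xi\leq C/\epsilon$ and
$|\Theta'|\asymp(t+\epsilon)n^{3}$. Thus $\Delta(1/n)\geq c(K)n^{-3}$, in
agreement with \cite{EFU,Jonker,Davie}. Along the ratios $p/q$ of consecutive
Fibonacci numbers, Lemma~\ref{L5} shows first that $h$ grows geometrically,
and then that $h\geq cq$. By (\ref{width}) these widths decay exponentially in
$q$. Hence $\Delta(1/(q+1))>\Delta(p/q)$ for all large Fibonacci ratios.

\section{Conclusions}

In the circle map model of tonality, the tolerance of a just interval to
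mistuning is the width of its tongue. At small fixed amplitude this tolerance
decreases strictly along every branch of the Farey tree, although it is not
ordered by the denominator. At any amplitude below $1$, the rule can fail only
at ratios whose continued fractions have bounded length.

The proof uses compactness, so it gives no numerical values for $K_{0}$ and
$\ell$. It leaves open the ratios with short continued fractions for
$K_{0}<K<1$, and the critical amplitude $K=1$. The results concern the
mathematical model; whether the auditory system follows it is an experimental
question.

\end{document}
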